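\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}

\newcommand{\F}{\mathbb{F}}
\newcommand{\e}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{\huge\bf Short odd cycles and the sphere-packing bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Counting a ball of radius $k$ gives the same bound for hypergraphs with no cycle of length at most $2k$ as for those with no cycle of length at most $2k+1$. It also gives the same bound, the Hamming bound, for codes of distance $2k+1$ and $2k+2$. We show that in the presence of linear structure the extra odd length always costs a polynomial factor.

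For every $q\geq 3$ and $k\geq 1$ there is $\e>0$ such that every $q$-ary linear code of length $n$ and distance $2k+2$ has redundancy at least $(k+\e)\log_q n-O(1)$. To our knowledge, this is the first improvement of the coefficient $k$ for any $k\geq 2$. The result extends to additive codes, to quantum stabilizer codes, and to nonlinear codes with a large kernel.

Furthermore, we show that for $r\geq 3$ an $n$-vertex linear $r$-uniform hypergraph with no linear cycle of length at most $2k+1$ has $O(n^{1+1/(k+\e)})$ edges, provided that a $p$-group of bounded class and exponent acts on it with boundedly many vertex orbits. We also show that in $\F_q^m$ Ruzsa's genus bound can be improved by a power for every equation of genus $g$ in more than $2g$ variables.
\end{abstract}

\section{Introduction}

An $r$-uniform hypergraph, or $r$-graph, is \emph{linear} if no pair of vertices lies in two edges. A \emph{linear cycle} of length $\ell\geq 3$ consists of $\ell$ cyclically ordered edges in which consecutive edges meet in one vertex, these $\ell$ vertices are distinct, and all other pairs of edges are disjoint. An $r$-graph has \emph{girth greater than $\ell$} if it is linear and has no linear cycle of length at most $\ell$. For graphs, odd cycles can be destroyed by deleting half of the edges. For $r\geq 3$ this is not so, since every edge carries a triangle. We study how much it costs to forbid one more odd length, both in hypergraphs and in the parallel problem for codes.

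\subsection{History}

If an $r$-graph has girth greater than $2k$ and minimum degree $\delta$, then a ball of radius $k$ has at least $(\delta-1)^k$ vertices. Hence an $n$-vertex $r$-graph of such girth has $O(n^{1+1/k})$ edges. Extending the theorem of Bondy and Simonovits \cite{BS}, Collier-Cartaino, Graber and Jiang \cite{CGJ} proved the same bound for linear $r$-graphs, $r\geq 3$, in which only one linear cycle, of length $2k$ or $2k+1$, is forbidden. Jiang, Ma and Yepremyan \cite{JMY} found linear cycles of many consecutive lengths in linear $r$-graphs of average degree $d$, the shortest of length $O(\log n/\log d)$. They asked whether it can be brought down to roughly $2\log n/\log d$, the value suggested by the ball.

It is natural to ask next whether the ball gives the truth. When only odd linear cycles are forbidden, it does for $r=3$ and $k\in\{2,3,4,6\}$, by a construction of Ergemlidze, Gy\H{o}ri and Methuku \cite{EGM}. Their examples contain many $4$-cycles. When all short cycles are forbidden, the expected answer is the following form of the girth conjecture, stated by Spiro and Verstra\"ete.

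\begin{conjecture}[see \cite{SV}]\label{conj:girth}
For all $r\geq 2$ and $\ell\geq 3$, the maximum number of edges in an $n$-vertex $r$-graph of girth greater than $\ell$ is $n^{1+1/\lfloor \ell/2\rfloor-o(1)}$.
\end{conjecture}

The conjecture is true for $\ell=3$ \cite{RS,EFR}, and for $\ell=4$ and small $r$ \cite{LV,HTT}. For $r\geq 3$ the $o(1)$ term is needed when $\ell=3$, by the $(6,3)$-theorem of Ruzsa and Szemer\'edi \cite{RS}, and when $\ell=5$, by a theorem of Conlon, Fox, Sudakov and Zhao \cite{CFSZ}. Both results rest on removal lemmas (see \cite{Zha} for longer cycles), and neither changes the exponent.

The same question has a long history in coding theory. A code $C$ of length $n$ over $q$ symbols has \emph{redundancy} $n-\log_q|C|$. If its distance is $2k+1$ or $2k+2$, then the balls of radius $k$ around its words are disjoint. This is the Hamming, or sphere-packing, bound
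\begin{equation}\label{eq:hamming}
|C|\leq \frac{q^n}{\binom nk (q-1)^k},
\end{equation}
and for fixed $q$ and $k$ it says that the redundancy is at least $k\log_q n-O(1)$. For $q=2$ the coefficient $k$ is attained by BCH codes. For $q\geq 3$ the best coefficient is unknown for most distances; see Yekhanin and Dumer \cite{YD}. Recently Yekhanin \cite{Yek} constructed nonlinear codes of distance $D$ with coefficient $D-3$ over every alphabet, which matches \eqref{eq:hamming} for $D=4$ and $D=5$.

Little has been proved in the other direction. Linear codes of distance four correspond to caps, so for $q\geq 3$ the work of Croot, Lev and Pach \cite{CLP} and of Ellenberg and Gijswijt \cite{EG} gives them a coefficient greater than $1$. Bennett \cite{Ben} applied the same method to sets with stronger independence properties, but his bounds were superseded by a counting argument \cite{TW}. For distance six the best result we know of is the following consequence of \cite{CFSZ}.

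\begin{theorem}[Haymaker, Tait and Timmons \cite{HTT}]\label{thm:HTT}
Let $q\geq 7$ be an odd prime power. Every $q$-ary linear code of length $n$ and distance $6$ has redundancy at least $2\log_q n+\omega(1)$.
\end{theorem}

A third version of the question concerns an equation
\begin{equation}\label{eq:equation}
c_1X_1+\dots+c_sX_s=0
\end{equation}
whose coefficients are nonzero and sum to zero. Its \emph{genus} $g$ is the largest number of nonempty parts in a partition of $\{1,\dots,s\}$ such that the coefficients in each part sum to zero. A solution is \emph{trivial} if, for each value that it takes, the coefficients of the variables with that value sum to zero. Ruzsa \cite{Ruz} showed that a subset of $\{1,\dots,N\}$ with only trivial solutions has size $O(N^{1/g})$. Whether the exponent is always right is a central problem in the area \cite{HS}. The same counting bound holds in $\F_q^m$, where the polynomial method is known to improve it for $g=1$. For related work over finite fields, see \cite{MT,Gya,FY}.

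\subsection{Our results}

All our savings are expressed through the quantity
\[
\e(b,h)=\frac{1}{32\,b^2\,h\,\log^2(8h)},\qquad b,h\geq 1 .
\]
Our main result is that linear codes of even distance over any nonbinary field miss the Hamming bound by a power of the length. A code over an abelian group $A$ is \emph{additive} if it is a subgroup of $A^n$. In particular, linear codes are additive.

\begin{theorem}\label{thm:linear}
Let $A$ be an abelian group of order $q\geq 3$, let $k\geq 1$ and $n\geq\max\{4,k\}$, and put $\e=\e(q,k+1)$. Every additive code $C\leq A^n$ of distance at least $2k+2$ satisfies
\[
|C|\leq \frac{4q^n}{\binom nk\, n^{\e}} .
\]
In particular, its redundancy is at least $(k+\e)\log_q n-O_k(1)$.
\end{theorem}

This replaces the term $\omega(1)$ in Theorem \ref{thm:HTT} by a multiple of $\log n$, and it covers every even distance and every $q\geq 3$. BCH codes show that it fails for $q=2$, and Hamming codes show that it can fail for distance $2k+1$. By Yekhanin's construction, additivity cannot simply be dropped when $k=1$. It can, however, be weakened a great deal. It is enough that membership in the code is an arbitrary function of $O(\log n)$ linear checks.

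\begin{theorem}\label{thm:kernel}
Let $A$, $q$, $k$ and $n$ be as in Theorem \ref{thm:linear}, and let $h\geq 1$. Let $C\subseteq A^n$ be a code of distance at least $2k+2$ that is a union of cosets of a subgroup of index at most $n^h$. Then
\[
|C|\leq \frac{4q^n}{\binom nk\, n^{\e(q,h)}} .
\]
\end{theorem}

A qubit has three kinds of errors, so in the quantum setting the saving already appears in the binary case. The next corollary improves the coefficient in the quantum Hamming bound, and it includes degenerate codes.

\begin{corollary}\label{cor:quantum}
Let $k\geq 1$ and $\e=\e(4,k+1)$. Every stabilizer code that encodes $n-m\geq 1$ qubits into $n$ qubits and has distance at least $2k+2$ satisfies $m\geq (k+\e)\log_2 n-O_k(1)$.
\end{corollary}

The same argument extends the Ellenberg--Gijswijt theorem to every genus.

\begin{theorem}\label{thm:genus}
Consider an equation \eqref{eq:equation} over $\F_q$ of genus $g$ with $s>2g$, and put $\e=\e(q,g+1)$. If $B\subseteq\F_q^m$ contains only trivial solutions, then $|B|=O_g(q^{m/(g+\e)})$.
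\end{theorem}

Every equation has $s\geq 2g$, and the case $s=2g$ has to be excluded. Indeed, if $\F_q$ has characteristic greater than $g$, then the set $\{(t,t^2,\dots,t^g):t\in \F_{q^{a}}\}\subseteq\F_q^{ga}$ has only trivial solutions to $X_1+\dots+X_g=X_{g+1}+\dots+X_{2g}$.

We now return to linear cycles. Call a finite $p$-group \emph{$b$-bounded} if the product of its nilpotency class and its exponent is at most $b$.

\begin{theorem}\label{thm:girth}
Let $r\geq 3$ and $k\geq 1$, and put $\e=\e(b,k+1)$. Let $H$ be an $n$-vertex $r$-graph of girth greater than $2k+1$. If a $b$-bounded $p$-group acts on $H$ by automorphisms with at most $t$ orbits on the vertices, then
\[
e(H)\leq 2r^2t^2\, n^{1+1/(k+\e)} .
\]
\end{theorem}

The action need not be free, and the group need not be abelian. In fixed characteristic, this is the kind of symmetry enjoyed by the generalized polygons of Lie type, and by the Ruzsa--Szemer\'edi type hypergraphs over finite fields used in \cite{HTT}. So no construction with such symmetry can establish Conjecture \ref{conj:girth} for $r\geq 3$ and odd $\ell$. Some hypothesis on the group is needed when $k=1$, since Behrend's construction \cite{Beh} can be carried out in a cyclic $p$-group. We do not settle Conjecture \ref{conj:girth} for arbitrary hypergraphs, nor the coding problem for arbitrary nonlinear codes.

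We have not optimized $\e(b,h)$. A more careful count, given in the appendix, yields for instance the following.

\begin{proposition}\label{prop:numbers}
Every $q$-ary linear code of length $n$ and distance $6$ has redundancy at least $2.013\log_q n-O(1)$ if $q$ is a power of $3$, and at least $2.014\log_q n-O(1)$ if $q\geq 4$ is a power of $2$.
\end{proposition}

The proofs replace the volume of a ball by a rank. When there are no cycles of length at most $2k+1$, a sphere of radius $k$ induces a disjoint union of small cliques, and these cliques are not single vertices because every edge has at least three vertices. So any matrix that is supported on adjacent pairs, and is nonzero on many of them, has rank comparable to the size of the sphere. On the other hand, there is such a matrix whose rank is polynomially smaller than the number of vertices.

The tools for the second step come from earlier work. The rank bound is that of Croot, Lev and Pach \cite{CLP}, and the dimension count is that of Ellenberg and Gijswijt \cite{EG}. Green \cite{Gre} used a polynomial supported on a very sparse set in his work on S\'ark\"ozy's theorem. Filtered group algebras were brought into the subject by Petrov \cite{Pet} and by Blasiak, Church, Cohn, Grochow and Umans \cite{BCCGU}, and the basis we use for permutation modules goes back to Alperin \cite{Alp}. Bounding a packing by the rank of a matrix that fits a graph is in the spirit of Haemers \cite{Hae}. Our contribution is to apply these tools to the sphere of radius $k$, where the comparison with the counting bound loses only a constant factor.

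Section \ref{section:notation} fixes notation. Section \ref{section:codes} contains the proofs for codes and equations, which need only abelian groups. Section \ref{section:cycles} contains the proof of Theorem \ref{thm:girth}, and Section \ref{section:conclusion} lists some open problems.

\section{Notation}\label{section:notation}

Logarithms without a subscript are to base $2$. We write $[n]=\{1,\dots,n\}$. For an abelian group $A$, an element $\alpha\in A$ and a set $X\subseteq[n]$, let $\alpha 1_X\in A^n$ be the word that equals $\alpha$ on $X$ and $0$ elsewhere. We abbreviate $\alpha 1_{\{i\}}$ to $\alpha e_i$. The \emph{weight} of a word is its number of nonzero coordinates.

Two distinct vertices of an $r$-graph $H$ are \emph{adjacent} if some edge contains both. We let $L_i(v)$ be the set of vertices at distance $i$ from $v$ under this relation. The \emph{incidence graph} of $H$ is the bipartite graph that joins each edge to its vertices. Suppose that $H$ is linear. A shortest cycle of the incidence graph has length at least $6$ and no shortcuts, so it corresponds to a linear cycle of $H$. Hence, if $H$ has girth greater than $\ell$, then every cycle of its incidence graph has length at least $2\ell+2$.

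A \emph{$b$-box} is a set $\cB=\prod_{i=1}^m\{0,\dots,q_i-1\}$ together with a function $w(a)=\sum_i w_ia_i$, where $q_i\geq 2$ and $w_i\geq 1$ are integers with $(q_i-1)w_i\leq b$. We write $\mu(\cB)$ for the average of $w$ over $\cB$. Note that $m\leq\log|\cB|$.

\section{Codes and equations}\label{section:codes}

We begin with three lemmas. The first is folklore.

\begin{lemma}\label{lem:folklore}
The following hold over any field.
\begin{itemize}
\item[(i)] A matrix with $c$ nonzero columns and at most $\Delta$ nonzero entries in each row has rank at least $c/\Delta$.
\item[(ii)] A $t$-dimensional space of vectors contains a vector with at least $t$ nonzero coordinates.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), take a set of rows that is a basis of the row space. Each nonzero column has a nonzero entry in one of these rows, so $c\leq\Delta\cdot\rank$. For (ii), there are $t$ coordinates onto which the space projects surjectively. Take a vector that equals $1$ on all of them.
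\end{proof}

\begin{lemma}\label{lem:box}
Let $d\geq 4$ and $h\geq 1$ be reals, and put
\[
J=\frac{\log d}{4\log(8h)},\qquad \e=\e(b,h).
\]
Let $\cB$ be a $b$-box with $|\cB|\leq d^h$, and let $\mu=\mu(\cB)$. Then
\begin{itemize}
\item[(B1)] at most $d/2$ points $a\in\cB$ have $w(a)<J$;
\item[(B2)] at most $|\cB|d^{-\e}$ points have $w(a)\leq \mu-J/2$, and at most $|\cB|d^{-\e}$ points have $w(a)\geq\mu+J/2$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $m\leq h\log d$. Put $x=1/(8h)$. A point with $w(a)<J$ has $\sum_i a_i<J$, so the number of such points is at most
\[
\sum_{a_1,\dots,a_m\geq 0}x^{a_1+\dots+a_m-J}=x^{-J}(1-x)^{-m}.
\]
Here $x^{-J}=d^{1/4}$. Since $1-x\geq 4^{-x}$ for $0\leq x\leq 1/2$, we also have $(1-x)^{-m}\leq 2^{2xm}\leq d^{1/4}$. The product is at most $\sqrt d\leq d/2$, which proves (B1).

For a uniformly random $a\in\cB$, the value $w(a)$ is a sum of $m$ independent variables with values in $[0,b]$. By Hoeffding's inequality, each of the two events in (B2) has probability at most
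\[
\exp\Big(-\frac{J^2}{2mb^2}\Big)\leq\exp\Big(-\frac{\log d}{32b^2h\log^2(8h)}\Big)\leq d^{-\e}.\qedhere
\]
\end{proof}

For a function $f$ on an abelian group $G$, let $M_f$ be the $G\times G$ matrix with entries $M_f(x,y)=f(y-x)$.

\begin{lemma}\label{lem:abelian}
Let $G$ be a finite abelian $p$-group of exponent at most $b$. Let $S\subseteq G$ have size $d\geq 4$, and suppose that $|G|\leq d^h$, where $h\geq 1$. Then there is a function $f:G\to\F_p$ that vanishes outside $S$, is nonzero on at least $d/2$ elements of $S$, and satisfies
\[
\rank M_f\leq 2|G|\,d^{-\e(b,h)} .
\]
\end{lemma}

\begin{proof}
Write $G$ as a direct sum of nontrivial cyclic groups with generators $g_1,\dots,g_m$ of orders $q_1,\dots,q_m$. Let $[x]$ denote the element of the group algebra $\F_p[G]$ corresponding to $x\in G$, and identify a function $f$ with $\sum_y f(y)[y]$. Put $z_i=[g_i]-1$. As $q_i$ is a power of $p$, we have $z_i^{q_i}=0$ and
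\[
\F_p[G]=\F_p[z_1,\dots,z_m]/(z_1^{q_1},\dots,z_m^{q_m}).
\]
So the monomials $z^a$ form a basis indexed by a $b$-box $\cB$ with $|\cB|=|G|$ and all $w_i=1$. For real $s$, let $V_s$ be the span of the monomials with $w(a)\geq s$. Then $V_sV_t\subseteq V_{s+t}$ for all $s$ and $t$.

Let $J$, $\e$ and $\mu$ be as in Lemma \ref{lem:box}. By (B1), $V_J$ has codimension at most $d/2$. Hence the functions in $V_J$ that vanish outside $S$ form a space of dimension at least $d/2$. By Lemma \ref{lem:folklore}(ii), one of them, say $f$, has at least $d/2$ nonzero values.

Row $x$ of $M_f$ is $[x]f$. Therefore the row space is spanned by the products $z^af$ with $a\in\cB$. By (B2), at most $|G|d^{-\e}$ of these have $w(a)\leq\mu-J/2$. All the others lie in $V_{\mu+J/2}$, which has dimension at most $|G|d^{-\e}$, again by (B2). The lemma follows.
\end{proof}

We can now prove the results on codes.

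\begin{proof}[\bf Proof of Theorem \ref{thm:kernel}]
Let $K\leq A^n$ be the given subgroup and put $\e=\e(q,h)$. We may assume that $C$ is nonempty. Our aim is to show that
\begin{equation}\label{eq:density}
\frac{|C|}{|A|^n}\leq\frac{4}{\binom nk n^{\e}} .
\end{equation}

Since $q\geq 3$, for some prime $p$ the group $A$ has a $p$-subgroup $A'$ with at least three elements. Some coset of $(A')^n$ meets $C$ in at least a $|C|/|A|^n$ proportion of its words. Translating this intersection into $(A')^n$ gives a code of distance at least $2k+2$. It is a union of cosets of $K\cap(A')^n$, whose index in $(A')^n$ is at most $n^h$. So in proving \eqref{eq:density} we may assume that $A$ is a $p$-group with at least three elements and exponent at most $q$.

Let $G=A^n/K$, and let $\sigma:A^n\to G$ be the quotient map. Let $R\subseteq C$ contain one word from each coset of $K$ in $C$, so that $|R|/|G|=|C|/|A|^n$. Choose distinct nonzero $\alpha,\beta\in A$, and put $\gamma=\beta-\alpha$ and $s_i=\sigma(\gamma e_i)$. Every nonzero word of $K$ is a difference of two codewords, so it has weight greater than $2$. Hence $s_1,\dots,s_n$ are distinct. Apply Lemma \ref{lem:abelian} to $S=\{s_1,\dots,s_n\}$, and let $f$ be the resulting function. The set $T=\{i:f(s_i)\neq 0\}$ has size at least $n/2$.

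We define a matrix $M$ as follows. Its rows are indexed by the pairs $(c,X)$, where $c\in R$ and $X$ is a $k$-subset of $[n]$. Its columns are indexed by the triples $(c',X',i)$, where $c'\in R$, $X'$ is a $k$-subset of $[n]$, and $i\in X'\cap T$. The corresponding entry is
\[
f\big(\sigma(c'+\alpha 1_{X'}+\gamma e_i)-\sigma(c+\alpha 1_X)\big).
\]
Thus $M$ arises from $M_f$ by selecting rows and columns, and $\rank M\leq 2|G|n^{-\e}$.

\begin{claim}\label{claim:entries}
The entry in row $(c,X)$ and column $(c',X',i)$ is nonzero if and only if $(c',X')=(c,X)$.
\end{claim}

If $(c',X')=(c,X)$, then the entry is $f(s_i)\neq 0$. Conversely, suppose that the entry is nonzero. Then the argument of $f$ equals $s_j$ for some $j$. So $\kappa:=c'-c+\xi$ lies in $K$, where
\[
\xi=(\alpha 1_{X'}+\gamma e_i)-(\alpha 1_X+\gamma e_j).
\]
As $i\in X'$, the word $\xi$ has weight at most $2k+1$. It is also the difference of the codewords $c+\kappa$ and $c'$. Hence $\xi=0$ and $c'=c+\kappa$, and so $c'=c$ by the choice of $R$. The $i$th coordinate of $\alpha 1_{X'}+\gamma e_i$ is $\beta$, whereas every coordinate of $\alpha 1_X$ is $0$ or $\alpha$. Since $\xi=0$, this forces $j=i$, and then $X'=X$. This proves the claim.

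By Claim \ref{claim:entries}, every column of $M$ is nonzero and every row has at most $k$ nonzero entries. The number of columns is
\[
|R|\,|T|\binom{n-1}{k-1}\geq\frac k2\,|R|\binom nk .
\]
Lemma \ref{lem:folklore}(i) now gives
\begin{equation}\label{eq:rank}
\frac12|R|\binom nk\leq\rank M\leq\rank M_f\leq 2|G|n^{-\e},
\end{equation}
which is \eqref{eq:density}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:linear}]
If $C$ has index greater than $n^{k+1}$, then the bound holds because $\e<1$. Otherwise apply Theorem \ref{thm:kernel} with $h=k+1$.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{cor:quantum}]
We use the standard description of stabilizer codes \cite{CRSS}. Let $A=\F_2^2$. The code is given by an $m$-dimensional subspace $S$ of $A^n$ that is contained in its symplectic dual $S^\perp$. The subspace $S^\perp$ has index $2^m$ in $A^n$, and the distance of the code is the least weight in $S^\perp\setminus S$. We may assume that $n$ is large in terms of $k$ and that $m\leq(k+1)\log n$.

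The words of $S^\perp$ of weight at most $2k+1$ all lie in $S$, so at most $m$ of them span all the rest. Hence they are all supported in one set $U$ of at most $(2k+1)m\leq n/2$ coordinates. The words of $S^\perp$ that vanish on $U$ form an additive code on the other $n'\geq n/2$ coordinates. It has distance at least $2k+2$ and index at most $2^m$. By Theorem \ref{thm:linear}, $2^m\geq\frac14\binom{n'}{k}(n')^{\e}$, and the corollary follows.
\end{proof}

For equations, the role of the three symbols $0,\alpha,\beta$ is played by a zero-sum part with at least three variables.

\begin{proof}[\bf Proof of Theorem \ref{thm:genus}]
Let $d=|B|$. We may assume that $d\geq\max\{4,2g\}$ and $q^m\leq d^{g+1}$, as otherwise there is nothing to prove. Take a partition $T_1,\dots,T_g$ of $[s]$ into zero-sum parts. Every part has at least two elements, and since $s>2g$ we may assume that $|T_1|\geq 3$. Choose $i_j\in T_j$ for each $j$, and choose $i'\in T_1\setminus\{i_1\}$. Put
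\[
\alpha_j=c_{i_j},\qquad \beta=c_{i'},\qquad \gamma=-\alpha_1-\beta .
\]
Then $\gamma\neq 0$, since otherwise $T_1$ could be split into two zero-sum parts.

Apply Lemma \ref{lem:abelian} to the set $S=\gamma B$ in $\F_q^m$ with $h=g+1$. Let $f$ be the resulting function, and let $B'=\{z\in B:f(\gamma z)\neq 0\}$, so that $|B'|\geq d/2$. For $g$-tuples $x$ and $y$ of elements of $B$, put
\[
u(x)=\alpha_1x_1+\sum_{j=2}^g\alpha_jx_j,\qquad v(y)=-\beta y_1+\sum_{j=2}^g\alpha_jy_j .
\]
Let $M$ be the matrix with entries $f(v(y)-u(x))$. Here $x$ ranges over the $g$-tuples of distinct elements of $B$, and $y$ ranges over those that also have $y_1\in B'$. There are at least $\frac12 g!\binom dg$ columns. None of them is zero, because $v(y)-u(y)=\gamma y_1$.

Suppose that the entry in row $x$ and column $y$ is nonzero. Then $u(x)-v(y)+\gamma z=0$ for some $z\in B$. This gives a solution of \eqref{eq:equation} in $B$, as follows. Set $X_{i_j}=x_j$ for all $j$, and set $X_{i'}=y_1$. Give the remaining variables of $T_1$ the value $z$, and for $j\geq 2$ give the remaining variables of $T_j$ the value $y_j$. This solution is trivial, so it takes at most $g$ distinct values. Since $x_1,\dots,x_g$ are distinct, $y$ is a permutation of $x$. So each row has at most $g!$ nonzero entries, and Lemma \ref{lem:folklore}(i) gives
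\[
\frac12\binom dg\leq\rank M\leq\rank M_f\leq 2q^md^{-\e}.
\]
Thus $d^{g+\e}=O_g(q^m)$.
\end{proof}

\section{Linear cycles in hypergraphs with symmetry}\label{section:cycles}

The proof of Theorem \ref{thm:girth} again compares two bounds on a rank. The lower bound holds in every hypergraph of large girth. The upper bound takes more work than Lemma \ref{lem:abelian}, since the group may be nonabelian and vertices may have nontrivial stabilizers.

\subsection{Girth forces large rank}

\begin{lemma}\label{lem:girth-rank}
Let $r\geq 3$ and $k\geq 1$. Let $H$ be an $n$-vertex $r$-graph of girth greater than $2k+1$ and minimum degree at least $\delta\geq 2$. Let $M$ be a $V(H)\times V(H)$ matrix over any field with $s$ nonzero entries, all at pairs of adjacent vertices. Then
\[
\rank M\geq\frac{s(\delta-1)^{k-1}}{r^2n}.
\]
\end{lemma}

\begin{proof}
The incidence graph $\Gamma$ of $H$ has no cycle of length less than $4k+4$. So every non-backtracking walk of length at most $2k+1$ in $\Gamma$ is the unique shortest path between its ends.

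Let $(y,z)$ be the position of a nonzero entry, and let $e$ be the edge containing $y$ and $z$. As $r\geq 3$, there is a vertex $x\in e\setminus\{y,z\}$. The walk $y,e,x$ extends in at least $(\delta-1)^{k-1}$ ways to a non-backtracking walk of length $2k$ in $\Gamma$. These walks end at distinct vertices $v$. Replacing the first vertex $y$ by $z$ keeps such a walk non-backtracking, so both $y$ and $z$ lie in $L_k(v)$. By averaging, there is a vertex $v$ such that the submatrix $M'$ on $L_k(v)\times L_k(v)$ has
\[
s'\geq\frac{s(\delta-1)^{k-1}}{n}
\]
nonzero entries.

Suppose that an edge $e$ contains two vertices $y,z\in L_k(v)$. In $\Gamma$, the distance from $v$ to $e$ is $2k-1$ or $2k+1$. It is not $2k+1$, since then there would be two shortest paths from $v$ to $e$, through $y$ and through $z$. Hence $e$ is the last edge on the unique shortest path from $v$ to $y$, and in particular $e$ is determined by $y$. It follows that each row and each column of $M'$ has at most $r$ nonzero entries. So $M'$ has at least $s'/r$ nonzero columns, and $\rank M\geq\rank M'\geq s'/r^2$ by Lemma \ref{lem:folklore}(i).
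\end{proof}

\subsection{Low-rank matrices on invariant graphs}

Let $G$ be a finite $p$-group. Let $I$ be the ideal of $\F_p[G]$ spanned by the elements $g-1$ with $g\in G$, and put $I^0=\F_p[G]$. For $i\geq 1$, let $D_i=\{g\in G:g-1\in I^i\}$. Write $\gamma_l(G)$ for the $l$th term of the lower central series. We use the following classical theorem.

\begin{theorem}[Jennings \cite{Jen}, Lazard \cite{Laz}, Quillen \cite{Qui}]\label{thm:jennings}
The sets $D_i$ are normal subgroups of $G$ with the following properties.
\begin{itemize}
\item[(i)] $D_i$ is generated by the $p^j$th powers of the elements of $\gamma_l(G)$, over all $l$ and $j$ with $lp^j\geq i$. Each quotient $D_i/D_{i+1}$ is elementary abelian.
\item[(ii)] For each $i$, choose elements of $D_i$ whose images form a basis of $D_i/D_{i+1}$, and give them weight $i$. List all chosen elements in any order as $g_1,\dots,g_u$, with weights $w_1,\dots,w_u$. Then for every $j\geq 0$ the products
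\[
(g_1-1)^{a_1}\cdots(g_u-1)^{a_u},\qquad 0\leq a_i\leq p-1,\quad \sum_i w_ia_i\geq j,
\]
form a basis of $I^j$.
\end{itemize}
\end{theorem}

The freedom in the order comes from Quillen's description of the associated graded algebra as a restricted enveloping algebra, together with the Poincar\'e--Birkhoff--Witt theorem. By (i), if $G$ is $b$-bounded then $D_i$ is trivial for $i>b/p$, so every weight satisfies $(p-1)w_i\leq b$.

For a $G$-set $Y$, let $\F_p[Y]$ be the corresponding permutation module. The next lemma is essentially in \cite{Alp}. We include the short deduction.

\begin{lemma}\label{lem:module}
Let a $b$-bounded $p$-group $G$ act transitively on $Y$, and let $y_0\in Y$. There are a $b$-box $\cB$ with $|\cB|=|Y|$, and elements $\tau_a\in G$ and $z_a\in I^{w(a)}$ for $a\in\cB$, such that
\begin{itemize}
\item[(M1)] for each $j\geq 0$, the vectors $z_ay_0$ with $w(a)\geq j$ form a basis of $I^j\F_p[Y]$;
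\item[(M2)] the $\tau_a$ and the $z_a$ span the same subspace of $\F_p[G]$;
\item[(M3)] $a\mapsto\tau_ay_0$ is a bijection from $\cB$ to $Y$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $L$ be the stabilizer of $y_0$. For each $i$, choose elements of $L\cap D_i$ whose images form a basis of $(L\cap D_i)D_{i+1}/D_{i+1}$, and extend them to a basis of $D_i/D_{i+1}$. The former group is isomorphic to $(L\cap D_i)/(L\cap D_{i+1})$, so in the first step we choose $\log_p|L|$ elements in total. List these last, and call the others $g_1,\dots,g_m$. Then $p^m=|Y|$. Let $\cB=\{0,\dots,p-1\}^m$, with the weights of $g_1,\dots,g_m$, and put
\[
\tau_a=g_1^{a_1}\cdots g_m^{a_m},\qquad z_a=(g_1-1)^{a_1}\cdots(g_m-1)^{a_m}.
\]
Expanding the powers gives (M2).

Since $\F_p[Y]=\F_p[G]y_0$ and $I^j$ is a two-sided ideal, we have $I^j\F_p[Y]=I^jy_0$. A product in Theorem \ref{thm:jennings}(ii) that involves one of the elements listed last ends in a factor $g-1$ with $g\in L$, and so it annihilates $y_0$. Hence $I^j\F_p[Y]$ is spanned by the $z_ay_0$ with $w(a)\geq j$. For $j=0$ this says that $|Y|$ vectors span $\F_p[Y]$, so they are linearly independent. This proves (M1). By (M2), the $|Y|$ points $\tau_ay_0$ also span $\F_p[Y]$, which proves (M3).
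\end{proof}

\begin{lemma}\label{lem:invariant}
Let a $b$-bounded $p$-group $G$ act transitively on each of $Y$ and $Z$. Suppose that $|Y|,|Z|\leq n\leq d^h$, where $d\geq 4$ and $h\geq 1$. Let $E\subseteq Y\times Z$ be a $G$-invariant set with $|E|\geq dn$. Then there is a $Y\times Z$ matrix $M$ over $\F_p$ that vanishes outside $E$, has at least $|E|/2$ nonzero entries, and satisfies
\[
\rank M\leq 2n\,d^{-\e(b,h)} .
\]
\end{lemma}

\begin{proof}
Let $J$ and $\e$ be as in Lemma \ref{lem:box}, and let $j=\lceil J\rceil$. Apply Lemma \ref{lem:module} to $Y$ and to $Z$, obtaining boxes $\cB_Y$ and $\cB_Z$ with average weights $\mu_Y$ and $\mu_Z$. The statement is unchanged by transposition, so we may assume that $\mu_Y\geq\mu_Z$. Below, $y_0$, $\tau_a$ and $z_a$ are those belonging to $Y$.

For $y\in Y$, let $N(y)=\{z\in Z:(y,z)\in E\}$. By transitivity, all these sets have size $d_0=|E|/|Y|\geq d$. By (M1) and (B1) for $Z$, the subspace $I^j\F_p[Z]$ has codimension at most $d/2\leq d_0/2$ in $\F_p[Z]$. By Lemma \ref{lem:folklore}(ii), it contains a vector $f$ that vanishes outside $N(y_0)$ and has at least $d_0/2$ nonzero coordinates.

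Using (M3), define $M$ by letting the row of the point $\tau_ay_0$ be $\tau_af$. This row vanishes outside $\tau_aN(y_0)=N(\tau_ay_0)$ and has at least $d_0/2$ nonzero entries. So $M$ vanishes outside $E$ and has at least $|E|/2$ nonzero entries.

By (M2), the row space of $M$ is spanned by the vectors $z_af$ with $a\in\cB_Y$. By (B2), at most $|Y|d^{-\e}$ of these have $w(a)\leq\mu_Y-J/2$. For every other $a$, we have $z_af\in I^{w(a)+j}\F_p[Z]$ and
\[
w(a)+j\geq\mu_Y+J/2\geq\mu_Z+J/2 .
\]
By (M1) and (B2) for $Z$, all these vectors lie in one subspace of dimension at most $|Z|d^{-\e}$. Hence $\rank M\leq(|Y|+|Z|)d^{-\e}\leq 2nd^{-\e}$.
\end{proof}

\subsection{Putting the two bounds together}

\begin{proof}[\bf Proof of Theorem \ref{thm:girth}]
Put $\delta=e(H)/n$ and $d=2\delta/t^2$. It suffices to show that
\begin{equation}\label{eq:goal}
d\leq 4r^2n^{1/(k+\e)} .
\end{equation}
This is clear if $d<4$ or $n>d^{k+1}$. So assume that $d\geq 4$ and $n\leq d^{k+1}$.

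Repeatedly deleting vertices of degree less than $\delta$ cannot remove all $\delta n$ edges. Hence $H$ has a subgraph of minimum degree at least $\delta$. Let $H'$ be the union of all such subgraphs, and let $n'$ be its number of vertices. Then $H'$ has minimum degree at least $\delta$ and is invariant under the group. In particular, $V(H')$ is a union of at most $t$ orbits.

By linearity, each vertex of $H'$ is adjacent in $H'$ to at least $(r-1)\delta\geq 2\delta$ others. So there are orbits $Y,Z\subseteq V(H')$, possibly equal, such that the set $E$ of pairs $(y,z)\in Y\times Z$ that are adjacent in $H'$ satisfies
\[
|E|\geq\frac{2\delta n'}{t^2}=dn' .
\]
Apply Lemma \ref{lem:invariant} with $n'$ in place of $n$ and with $h=k+1$. Extend the resulting matrix by zeros to a $V(H')\times V(H')$ matrix $M$. It has at least $dn'/2$ nonzero entries, all at adjacent pairs, and its rank is at most $2n'd^{-\e}$.

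Since $\delta\geq d/2\geq 2$, we have $\delta-1\geq d/4$. Lemma \ref{lem:girth-rank}, applied to $H'$, now gives
\[
\frac{d}{2r^2}\Big(\frac d4\Big)^{k-1}\leq\rank M\leq 2n'd^{-\e}.
\]
Thus $d^{k+\e}\leq 4^kr^2n$, and \eqref{eq:goal} follows.
\end{proof}

\section{Concluding remarks}\label{section:conclusion}

Lemma \ref{lem:girth-rank} uses no symmetry. It places a condition on any family of hypergraphs that attains the bound of Conjecture \ref{conj:girth} for $r\geq 3$ and odd $\ell$, with minimum degree $n^{1/\lfloor\ell/2\rfloor-o(1)}$. Over every field, every matrix supported on the adjacent pairs and nonzero on a constant proportion of them must have rank $n^{1-o(1)}$. Symmetry was used only to produce a matrix that violates this condition.

\begin{question}
Is it true that for every $r\geq 3$ and every $k\geq 2$ there is $\e>0$ such that all $n$-vertex $r$-graphs of girth greater than $2k+1$ have $O(n^{1+1/k-\e})$ edges?
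\end{question}

\begin{question}
Let $q\geq 3$ and $k\geq 2$. Does the conclusion of Theorem \ref{thm:linear} hold, with some $\e>0$, for all codes of distance $2k+2$?
\end{question}

For $k=1$ the answer to both questions is negative, by \cite{RS,EFR} and \cite{Yek}. Our proofs treat all $k\geq 1$ alike, so a positive answer would need an additional idea.

Finally, for fixed $q$ our gain in the coefficient has order $1/(k\log^2k)$, which is much smaller than the gap between the Hamming bound and the known constructions.

\begin{question}
For fixed $q\geq 3$, can the constant $\e$ in Theorem \ref{thm:linear} be taken independent of $k$, at the cost of a constant factor depending on $k$?
\end{question}

\section{Appendix}

\begin{proof}[\bf Proof of Proposition \ref{prop:numbers}]
Let $p$ be the characteristic of $\F_q$, and let $C$ be the code. Then $G=\F_q^n/C$ is elementary abelian, say of order $N=p^m$, and the redundancy of $C$ is $\log_qN$. For $\theta>0$, put
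\[
\psi(\theta)=\inf_{0<x\leq 1}\log_p\big(x^{-\theta}(1+x+\dots+x^{p-1})\big).
\]
As in the proof of (B1), the number of $a\in\{0,\dots,p-1\}^m$ with $\sum_i a_i\leq\theta m$ is at most $N^{\psi(\theta)}$.

Fix $0<\eta<p-1$ and put $\theta=(p-1-\eta)/2$. Suppose first that $N^{\psi(\eta)}\leq n/2$. Then the proof of Lemma \ref{lem:abelian} works for a set $S$ of size $n$ with $J=\eta m$. Here $\mu=(p-1)m/2$, so $\mu-J/2=\theta m$. By the symmetry $a_i\mapsto p-1-a_i$, each of the two counts in (B2) is at most $N^{\psi(\theta)}$. So we obtain $f$ with $\rank M_f\leq 2N^{\psi(\theta)}$. The first two inequalities in \eqref{eq:rank}, with $K=C$ and $k=2$, then give $N^{\psi(\theta)}\geq\frac14\binom n2$. Hence, whether or not $N^{\psi(\eta)}\leq n/2$,
\[
\log_qN\geq\min\Big\{\frac1{\psi(\eta)},\frac{2}{\psi(\theta)}\Big\}\log_qn-O(1).
\]

For $p=3$, take $\eta=0.2$, so that $\theta=0.9$. The choices $x=0.18$ and $x=0.86$ show that $\psi(0.2)<0.49$ and $\psi(0.9)<0.9932$. So the minimum exceeds $2.013$.

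For $p=2$, the function $\psi$ agrees with the binary entropy function on $(0,1/2]$. Take $\eta=0.1$, so that $\theta=0.45$. Then $\psi(0.1)<0.47$ and $\psi(0.45)<0.9928$. So the minimum exceeds $2.014$.
\end{proof}

\end{document}
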